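# The FPP bound for all reductive $p$-adic groups, block by block

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an unconditional "fundamental parallelepiped" (FPP) bound for the unitary dual of every connected reductive group over every non-archimedean local field. The bound is adapted to each Bernstein component. It determines the convex hull of the unitary exponents exactly, and it answers a question of Tadić. We deduce a strengthening of the FPP conjecture of Jiang, Liu, Lo and Mason-Brown from two basic properties of a semisimple Langlands correspondence. These properties are known in characteristic $p>3$. We also remove the Kazhdan–Lusztig hypothesis, and the restriction to pure inner forms, from their theorem.

## 1. Introduction

Let $k$ be a non-archimedean local field and let $G$ be the group of $k$-points of a connected reductive group.

A semisimple parameter $\lambda:W_k\to{}^LG$ factors uniquely as
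$$\lambda(w)=\lambda_0(w)\,|w|^{x},$$
where $\lambda_0$ is bounded and $x\in\mathfrak g^\vee$ is hyperbolic and fixed by $\lambda_0(W_k)$. We call $x$ the *exponent* of $\lambda$. The *infinitesimal character* of an $L$-parameter $\phi$ is $\lambda_\phi(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.

Let $\mathfrak j$ be a complex reductive Lie algebra. We say that $x\in\mathfrak j$ *lies in the FPP of $\mathfrak j$* if $0\le\beta(x)\le1$ for all simple roots $\beta$, for some Cartan subalgebra containing $x$ and some positive system.

### 1.1. Previous results

The FPP conjecture for real groups is due to Adams, Miller and Vogan (see [Mi]), and was proved in [DM]. Jiang, Liu, Lo and Mason-Brown [JLLM] conjectured a $p$-adic analogue: if $\pi$ is irreducible and unitary with $L$-parameter $\phi$, then the exponent of $\lambda_\phi$ lies in the FPP of $\mathfrak g^\vee$.

Their Theorem 1.3 proves this in characteristic $0$ under three assumptions:

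- $G$ is a pure inner form of a quasi-split group;
- there is a bijective enhanced local Langlands correspondence compatible with the Langlands classification;
- this correspondence satisfies the Kazhdan–Lusztig hypothesis.

The last two are known for classical groups, principal series of quasi-split groups, and unipotent representations [So]. In [JLLM, §4] the authors show that their bound need not be sharp on a given Bernstein component. Following [CFMMX], they suggest improving it by replacing $G^\vee$ with a centralizer.

For symplectic and odd orthogonal groups, Tadić proved a better bound in terms of cuspidal reducibility points ([T2], [T3, Prop. 3.2]). It is remarked in [JLLM] that this bound does not seem to extend beyond classical groups. Tadić also showed that, for classical groups, the exponent of the cuspidal support of a unitary representation is dominated by that of the trivial representation. He asked whether this holds more generally [T3, after Thm. 1.2].

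Finer results exist for particular groups, for example [T1], [AM] and [Lo]. I know of no earlier unconditional FPP bound valid for all $G$.

### 1.2. New results

Every irreducible representation of $G$ has a cuspidal support $(M,\sigma_\nu)$. Here $\sigma$ is a unitary supercuspidal representation of a Levi subgroup $M$, and $\sigma_\nu$ is its twist by the positive character attached to $\nu\in\mathfrak a_M^*$. A reduced root $\alpha$ of the split centre of $M$ determines a Levi subgroup $M_\alpha$ in which $M$ is maximal. Define
$$\Phi_\sigma=\bigcup_\alpha\{\gamma\in\mathbb R\alpha\smallsetminus\{0\}:\ \text{the representation of $M_\alpha$ induced from $\sigma_\gamma$ is reducible}\}.$$
These reducibility points form a root system, not necessarily crystallographic. Fix a Weyl-invariant inner product and put
$$S(\nu)=\{\gamma\in\Phi_\sigma:\ |(\nu,\gamma)|\le(\gamma,\gamma)\}.$$

**Theorem A.** *Let $k$ and $G$ be arbitrary. If an irreducible unitary representation of $G$ has cuspidal support $(M,\sigma_\nu)$, then*
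$$\nu\in\operatorname{span}S(\nu).$$
*Equivalently, $\nu\in\operatorname{span}\Phi_\sigma$, and this space has a basis $\beta_1,\dots,\beta_r\in\Phi_\sigma$ with $(\beta_i,\beta_j)\le0$ for $i\ne j$ and*
$$0\le(\nu,\beta_i)\le(\beta_i,\beta_i)\qquad(1\le i\le r).$$

For the unramified principal series of a split group, with $\sigma=1$, the set $\Phi_\sigma$ consists of the halves of the roots, and this is the FPP inequality. In [JLLM, Example 4.1] it gives the exact bound $|b|\le\frac12$ in place of $|b|\le1$.

Now take a classical group and $\sigma=\kappa^{\otimes n}\otimes\sigma_0$, where $\kappa|\det|^s\rtimes\sigma_0$ reduces at $s=a\ge\frac12$. Then $\Phi_\sigma=\{\pm ae_i,\ \frac12(\pm e_i\pm e_j)\}$. Theorem A says that every $|\nu_i|$ is linked to some $|\nu_j|\le a$ by steps of size at most $1$ among the numbers $|\nu_l|$. This is Tadić's bound. One cannot always take the $\beta_i$ to be simple roots of $\Phi_\sigma$: for $n=2$ and $a>1$, the point $\nu=(a,0)$ supports tempered representations, although $\nu_1-\nu_2>1$.

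**Theorem B.** *Let $k$ and $G$ be arbitrary. Let $U_\sigma$ be the set of $\nu\in\mathfrak a_M^*$ such that $(M,\sigma_\nu)$ is the cuspidal support of an irreducible unitary representation.*

1. *The convex hull of $U_\sigma$ is exactly the Minkowski sum $Z_\sigma=\sum_{\gamma\in\Phi_\sigma/\pm}[-\gamma,\gamma]$.*
2. *We have $Z_\sigma\subset\operatorname{conv}(W\rho_0)$, where $W$ is the relative Weyl group and $\rho_0$ is the half-sum, with multiplicities, of the positive relative roots.*

Thus $Z_\sigma$ is the best possible convex bound, and Tadić's question has a positive answer for every $G$.

We turn to parameters. Let $\mathfrak j_\lambda\subset\mathfrak g^\vee$ be the fixed subalgebra of $\lambda_0(W_k)$. It is reductive and contains the exponent of $\lambda$. Suppose that each irreducible representation $\pi$ of each Levi subgroup $L\subseteq G$ is given a conjugacy class of semisimple parameters $\lambda_\pi:W_k\to{}^LL$. Consider two properties.

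- **(P1)** If $\pi$ has cuspidal support $(M,\sigma_\nu)$, then $\lambda_\pi$ is the composite of $\lambda_\sigma|\cdot|^\nu$ with ${}^LM\to{}^LL$.
- **(P2)** If $\pi$ is a discrete series representation of $L$ whose cuspidal support has corank at most $1$ in $L$, then $\lambda_\pi=\lambda_\phi$ for some tempered $L$-parameter $\phi$.

Discrete series representations are always taken to be unitary.

**Theorem C.** *Assume (P1) and (P2). For every irreducible unitary representation $\pi$ of $G$, the exponent of $\lambda_\pi$ lies in the FPP of $\mathfrak g^\vee$. Moreover, it lies in the derived algebra of $\mathfrak j_{\lambda_\pi}$ and in the FPP of $\mathfrak j_{\lambda_\pi}$.*

The second assertion is the improvement suggested in [JLLM, §4].

**Theorem D.** *The following hold unconditionally.*

1. *Let $\operatorname{char}k=p>3$ and let $G$ be arbitrary. Then the conclusions of Theorem C hold for the Genestier–Lafforgue (equivalently, Fargues–Scholze) parameters.*
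2. *Let $\operatorname{char}k=0$ and let $G$ be quasi-split. Let $\pi$ be irreducible and unitary with cuspidal support $(M,\sigma_\nu)$, where $\sigma$ is generic. Then $\nu$ lies in the FPP of $\mathfrak g^\vee$. So does the exponent of $\lambda_\phi|\cdot|^\nu$, for every tempered parameter $\phi$ of $M$.*

Part 2 covers all generic unitary representations of all quasi-split groups, in every residual characteristic.

The hypotheses of [JLLM] do not formally include (P1). We therefore also prove a statement that contains their theorem.

**Theorem E.** *Let $k$ and $G$ be arbitrary. Suppose each irreducible tempered representation $\tau$ of each standard Levi subgroup is given a tempered $L$-parameter $\phi_\tau$. If $\pi$ has Langlands data $(P,\tau,\nu)$, put $\phi_\pi=\phi_\tau|\cdot|^\nu$. Assume:*

- **(S)** *all constituents of any one standard module of $G$ have the same infinitesimal character.*

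*Then for every irreducible unitary $\pi$, the exponent of $\lambda_{\phi_\pi}$ lies in the FPP of $\mathfrak g^\vee$.*

Condition (S) is already needed to state the Kazhdan–Lusztig hypothesis in [JLLM, §2.5]. Theorem E uses no multiplicity formula, no enhancements, no bijectivity, and no condition on the inner form.

**What is not proved.** For general $G$ in characteristic $0$, the statement in terms of $L$-parameters remains conditional. The Fargues–Scholze parameters satisfy (P1), so for them only (P2) is missing.

**Method.** Proving non-unitarity with an unbounded Hermitian family is a known idea, used in [T2] and [JLLM]. The new ingredient is a canonical direction of deformation, the projection of $\nu$ to $S(\nu)^\perp$. Because it is canonical, every symmetry of the cuspidal support respects it, including those coming from $R$-groups. This gives both irreducibility and the Hermitian property.

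## 2. Notation and quoted results

Fix a maximal split torus $A_0$, with Weyl group $W$. Fix a special maximal compact subgroup $K$ in good position, so that $K$ contains representatives of $W$. Levi subgroups contain $A_0$, and $W^M$ is the Weyl group of $M$.

We view $\mathfrak a_M^*=X^*(M)\otimes\mathbb R$ as a subspace of $X^*(A_0)\otimes\mathbb R$, which carries a $W$-invariant inner product. Let $p_M$ be the orthogonal projection to $\mathfrak a_M^*$. It is the average over $W^M$.

Let $P=MN$ be a parabolic subgroup, with opposite $\bar P$. The *roots of $P$* are the roots of the split centre $A_M$ in $N$, and $\rho_P$ is their half-sum with multiplicities. An element $y\in\mathfrak a_M^*$ is *$P$-dominant* if $(y,\alpha)\ge0$ for all roots $\alpha$ of $P$.

We write $i_P$ and $r_P$ for normalized induction and the normalized Jacquet functor. The Hermitian dual of $X$ is $X^\dagger$, so $(i_PX_\nu)^\dagger\cong i_P(X^\dagger)_{-\nu}$. For an irreducible representation $X$ of $M$, let $\varepsilon(X)\in\mathfrak a_M^*$ be the element such that $X_{-\varepsilon(X)}$ has unitary central character. In particular, $\sigma_\nu$ determines both $\sigma$ and $\nu$.

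The following facts hold in every characteristic.

**(F1) Jacquet functors** ([BZ], [Re, Ch. VI]). A representation of finite length is a direct sum according to cuspidal support. For $Q=LU$,
$$\operatorname{Hom}_G(\pi,i_QX)=\operatorname{Hom}_L(r_Q\pi,X),\qquad \operatorname{Hom}_G(i_QX,\pi)=\operatorname{Hom}_L(X,r_{\bar Q}\pi).$$
The geometric lemma says that $r_Qi_PX$ has a filtration with graded pieces
$$i^L_{L\cap wPw^{-1}}\,w\big(r^M_{M\cap w^{-1}Qw}X\big),\qquad w\in W^L\backslash W/W^M.$$

**(F2) Exponents** ([Ca, §4], [Wa, III.2]). Let $\pi$ be irreducible and let $X$ be a constituent of $r_P\pi$. If $\pi$ is tempered, then $\varepsilon(X)$ is a non-negative combination of the roots of $P$. If $\pi$ is unitary, then
$$(\varepsilon(X)+\rho_P,\,y)\ge0\quad\text{for all $P$-dominant }y.\tag{1}$$
To see (1), let $K'$ be a small compact open subgroup with an Iwahori factorization. Let $a\in A_M$ satisfy $|\alpha(a)|\le1$ for all roots $\alpha$ of $P$. Then $\pi(a)$ followed by averaging over $K'$ has norm at most $1$ on $\pi^{K'}$. This operator induces the action of $a$ on the $K'\cap M$-invariants of the unnormalized Jacquet module, which form a quotient of $\pi^{K'}$.

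**(F3) Intertwining operators** ([Wa, IV.1, IV.3]). Let $P,P'$ have the same Levi factor and let $X$ have finite length. The standard operator $J_{P'|P}(X):i_PX\to i_{P'}X$ is rational in unramified twists of $X$, functorial in $X$, and compatible with induction in stages. It is a product of operators induced from the groups $M_\alpha$, one for each reduced root $\alpha$ of $P$ that is not a root of $P'$.

**(F4) Corank one** (Harish-Chandra and Silberger: [Si1, §5.4], [Si2, §1]; see also [He2, §§1.2–1.10]). Let $\sigma$ be unitary supercuspidal. Let $P,\bar P$ be the parabolic subgroups of $M_\alpha$ with Levi factor $M$, and let $\mu_\alpha$ be Harish-Chandra's $\mu$-function for $M_\alpha$. One of the following holds.

(a) $\Phi_\sigma\cap\mathbb R\alpha=\emptyset$. For every $\nu\in\mathfrak a_M^*$, the function $\mu_\alpha$ is regular and non-zero at $\sigma_\nu$, and $J_{\bar P|P}$ and $J_{P|\bar P}$ are regular and bijective there.

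(b) $\Phi_\sigma\cap\mathbb R\alpha=\{\pm\gamma\}$. In this case:

- Some element of $N_{M_\alpha}(M)$ fixes $\sigma$ and acts on $\mathfrak a_M^*$ as the reflection $s_\gamma$.
- As a function of $t=(\nu,\gamma)/(\gamma,\gamma)$, the function $\mu_\alpha(\sigma_\nu)$ has a double zero at $0$ and simple poles at $\pm1$. For all other real $t$, the conclusions of (a) hold.
- The representation $i_P\sigma_{t\gamma}$ is irreducible and unitary for $|t|<1$, and $i_P\sigma_\gamma$ has a discrete series constituent.

The stabilizer of $\sigma$ in $N_G(M)$ preserves $\Phi_\sigma$. So by (F4), $\Phi_\sigma$ is a *root system* in the sense of [Hu, §1.2]: a finite set of non-zero vectors, stable under its own reflections, whose only proportional elements are the pairs $\pm\gamma$.

**(F5) Heiermann's criterion** ([He1, Cor. 8.7]). Let $M\subseteq L$ and $p_L(\nu)=0$. Then $(M,\sigma_\nu)$ is the cuspidal support of a discrete series representation of $L$ if and only if the orders of the poles of the $\mu_\alpha$ at $\sigma_\nu$ add up to $\dim\mathfrak a_M^*/\mathfrak a_L^*$. Here $\alpha$ runs over the reduced roots of $A_M$ in $L$ up to sign, and zeros count negatively.

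## 3. A lemma on root systems

Let $\Phi$ be a root system in a Euclidean space, which it need not span. For a vector $\nu$, define $S(\nu)$ as in §1.2 and put
$$E(\nu)=\operatorname{span}S(\nu),\qquad \omega(\nu)=\text{the orthogonal projection of $\nu$ to }E(\nu)^\perp.$$
If $g$ is an isometry preserving $\Phi$, for example $g=-1$, then
$$\omega(g\nu)=g\,\omega(\nu).\tag{2}$$

Choose a positive system $\Phi^+$ for which $\nu$ is dominant, and put $\rho=\sum_{\gamma\in\Phi^+}\gamma$. If $\gamma\in\Phi^+$ is not simple, there is a simple root $\delta$ with $(\gamma,\delta)>0$. For any such $\delta$, the root $s_\delta\gamma=\gamma-c\delta$ is positive, with $c>0$. We call $\gamma\mapsto s_\delta\gamma$ a *descent*. Repeated descents end at a simple root. A descent preserves length and does not increase $(\nu,\gamma)$. Hence
$$\text{descents preserve }S(\nu)\cap\Phi^+.\tag{3}$$
For simple $\delta$ we have $s_\delta\rho=\rho-2\delta$, so $(\rho,\delta)=(\delta,\delta)$. A descent therefore strictly decreases $(\rho,\gamma)$, and
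$$(\rho,\gamma)\ge(\gamma,\gamma)\quad\text{for }\gamma\in\Phi^+,\text{ with equality exactly when $\gamma$ is simple.}\tag{4}$$

Let $Z=\sum_{\gamma\in\Phi^+}[-\gamma,\gamma]$. Its support function is $y\mapsto\sum_{\gamma\in\Phi^+}|(\gamma,y)|=(\rho,y^+)$, where $y^+$ is the dominant conjugate of $y$ under the reflection group $W(\Phi)$. Hence $Z=\operatorname{conv}(W(\Phi)\rho)$.

**Lemma 1.** *Write $E=E(\nu)$ and $\omega=\omega(\nu)$.*

1. *For $t\ge0$ we have $S(\nu+t\omega)=S(\nu)$ and $\omega(\nu+t\omega)=(1+t)\omega$.*
2. *If $\omega=0$, then $E=\operatorname{span}\Phi$, and $E$ has a basis in $S(\nu)\cap\Phi^+$ with pairwise non-positive inner products.*
3. *If $\omega=0$, then $\nu\in Z$.*

*Proof.* Let $\gamma\in S(\nu)\cap\Phi^+$. If $\gamma\mapsto\gamma-c\delta$ is a descent, then $\delta\in E$ by (3). Repeating this shows that all simple roots occurring in $\gamma$ lie in $E$. So $E$ is spanned by a set $I$ of simple roots, and $\omega$ is the average of $\nu$ over the group $W_I$ generated by their reflections.

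The group $W_I$ preserves $\Phi^+\smallsetminus E$, and $(\nu,\gamma)>(\gamma,\gamma)$ on this set. Averaging gives
$$(\omega,\gamma)>(\gamma,\gamma)>0\qquad(\gamma\in\Phi^+\smallsetminus E).\tag{5}$$
Thus adding $t\omega$ to $\nu$ leaves $(\nu,\gamma)$ unchanged for $\gamma\in E$, and does not decrease it for $\gamma\in\Phi^+\smallsetminus E$. This proves part 1.

Assume $\omega=0$. Then $\Phi\subset E$ by (5). Let $C$ be the cone generated by $S(\nu)\cap\Phi^+$. It is pointed and spans $E$. Let $\beta_1,\dots,\beta_r\in S(\nu)\cap\Phi^+$ generate its extreme rays.

Suppose two of them, $\beta\neq\beta'$, satisfy $(\beta,\beta')>0$. Let $\Pi$ be the plane they span. Then $C\cap\Pi$ is the cone generated by $\beta$ and $\beta'$. Apply (3) to the root system $\Phi\cap\Pi$, with positive system $\Phi^+\cap\Pi$. It shows that some simple root of $\Phi\cap\Pi$ lies in $S(\nu)$, hence in $C\cap\Pi$. Being simple, it equals $\beta$ or $\beta'$, say $\beta$. By (3) again, $s_\beta\beta'=\beta'-c\beta$ lies in $C\cap\Pi$, with $c>0$. This is a contradiction.

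So $(\beta_i,\beta_j)\le0$ for $i\neq j$. Such vectors in an open half-space are linearly independent. This proves part 2.

For part 3, put $\eta=\rho-\nu\in E$. By (4), $(\eta,\beta_i)\ge0$ for all $i$. Write $\eta=\eta_+-\eta_-$, where $\eta_\pm$ are non-negative combinations of disjoint sets of the $\beta_i$. Then $0\le(\eta,\eta_-)\le-(\eta_-,\eta_-)$, so $\eta_-=0$. Hence $\rho-\nu$ is a non-negative combination of positive roots. For every $y$ we get $(\nu,y)\le(\nu,y^+)\le(\rho,y^+)$, so $\nu\in Z$. ∎

Part 2 shows that the two formulations of Theorem A are equivalent.

## 4. Proof of Theorem A

We first state the deformation argument in the form we need. We realize all the representations $i_Q\tau_\xi$, for $\xi\in\mathfrak a_L^*$, on one space by restricting functions to $K$. A family of intertwining maps is *continuous* if it is continuous on the $K'$-invariants for every open subgroup $K'\subset K$.

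**Lemma 2.** *Let $Q=LU$ be a parabolic subgroup, $\tau$ an irreducible representation of $L$, and $\omega\in\mathfrak a_L^*$ non-zero and $Q$-dominant. Put $I_t=i_Q\tau_{t\omega}$. Assume:*

1. *some $w\in N_G(L)$ satisfies $wQw^{-1}=\bar Q$, $w\tau\cong\tau^\dagger$ and $w\omega=-\omega$;*
2. *for $t\ge0$, the representation $I_t$ has a unique irreducible quotient $\pi_t$, and there is a continuous family of $G$-maps $J_t:I_t\to i_{\bar Q}\tau_{t\omega}$ with irreducible images;*
3. *for every open subgroup $K'\subset K$, the dimension of $\pi_t^{K'}$ is independent of $t\geq 0$.*

*Then $\pi_0$ is not unitary.*

*Proof.* We may take $w\in K$. Translation by $w$ and a fixed isomorphism $w\tau\cong\tau^\dagger$ give isomorphisms
$$i_{\bar Q}\tau_{t\omega}\cong i_Q(\tau^\dagger)_{-t\omega}=I_t^\dagger,$$
whose underlying linear map does not depend on $t$. Composing with $J_t$ gives a continuous family of invariant sesquilinear forms $B_t$ on $I_t$. The quotients of $I_t$ by the left and right kernels of $B_t$ are irreducible. So both equal $\pi_t$, and $B_t$ descends to a non-degenerate form on $\pi_t$.

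By Schur's lemma, $\overline{B_t(f',f)}=c(t)B_t(f,f')$ with $|c(t)|=1$. The function $c$ is continuous, since $B_t\neq0$. Multiplying $B_t$ by a continuous square root of $c(t)$, we may assume that $B_t$ is Hermitian.

On the finite-dimensional space of $K'$-invariants, $B_t$ has constant rank by assumption 3, and hence constant signature. If $\pi_0$ is unitary, then $B_0$ is semidefinite. It follows that every $B_t$ is semidefinite and every $\pi_t$ is unitary.

By (F1), $\tau_{t\omega}$ embeds in $r_{\bar Q}\pi_t$. Apply (1) to $\bar Q$ and $y=-\omega$. This gives $(\varepsilon(\tau)+t\omega-\rho_Q,\omega)\le0$ for all $t\ge0$, which is false for large $t$. ∎

Now fix $(M,\sigma)$ and $\nu\in\mathfrak a_M^*$, and form $\omega=\omega(\nu)$ using $\Phi=\Phi_\sigma$. Let $Q=LU$ be the parabolic subgroup defined by $\omega$. That is, $L\supseteq M$ has the roots $\alpha$ of $A_M$ with $(\omega,\alpha)=0$, and $U$ has those with $(\omega,\alpha)>0$. Then $\omega\in\mathfrak a_L^*$.

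The next result is an unconditional counterpart of [JLLM, Thm. 3.6] and of Tadić's irreducibility criterion [T3, Prop. 3.1].

**Proposition 3.** *Induction $\tau\mapsto i_Q\tau$ is a bijection from the irreducible representations of $L$ with cuspidal support $(M,\sigma_\nu)$ to those of $G$ with the same cuspidal support. For such $\tau$ and all $t\ge0$, the representation $i_Q\tau_{t\omega}$ is irreducible, and there is a continuous family of isomorphisms $J_t:i_Q\tau_{t\omega}\to i_{\bar Q}\tau_{t\omega}$.*

*Proof.* For a finite length representation $X$ of $L$, let $X^\theta$ be its direct summand with cuspidal support $(M,\sigma_\nu)$, up to $L$-conjugacy.

*Step 1: $(r_{\bar Q}i_Q\tau)^\theta\cong\tau$.* In the geometric lemma, the trivial double coset contributes $\tau$. The constituents of the piece indexed by $w$ have cuspidal supports $g(M,\sigma_\nu)$ with $g\in LwL$.

Suppose this piece contributes to the $\theta$-part. Then some $g\in LwL$ fixes $(M,\sigma_\nu)$. It fixes $\sigma$ and $\nu$, hence $\omega$ by (2). So $g$ normalizes $Q$ and $\bar Q$, and $g\in Q\cap\bar Q=L$. Thus only the trivial double coset contributes.

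*Step 2: the isomorphisms $J_t$.* Choose a parabolic subgroup $R$ of $L$ with Levi factor $M$ and an embedding $\tau\hookrightarrow X=i_R^L\sigma_\nu$. Put $P=RU$ and $P'=R\bar U$. By (F3), $J_{P'|P}$ and $J_{P|P'}$ are products of corank one operators, indexed by the reduced roots $\alpha$ of $A_M$ in $U$.

If $\gamma\in\Phi_\sigma\cap\mathbb R\alpha$ for such an $\alpha$, then $(\omega,\gamma)\neq0$. So $\gamma\notin S(\nu)$, and $S(\nu)=S(\nu+t\omega)$ by Lemma 1. By (F4), every factor is regular and bijective at $\sigma_{\nu+t\omega}$ for all $t\ge0$.

By induction in stages, the two operators are $J_{\bar Q|Q}(X_{t\omega})$ and $J_{Q|\bar Q}(X_{t\omega})$. By functoriality they restrict to injections in both directions between $i_Q\tau_{t\omega}$ and $i_{\bar Q}\tau_{t\omega}$. These representations have finite length, so the injections are isomorphisms. They are continuous in $t$.

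*Step 3: irreducibility.* By Step 1 and (F1), $\operatorname{Hom}_G(i_Q\tau,i_{\bar Q}\tau)=\mathbb C J_0$. Let $\pi$ be an irreducible quotient of $i_Q\tau$. By (F1), $\tau$ embeds in $r_{\bar Q}\pi$. By Step 1, $(r_{\bar Q}\pi)^\theta$ is then a non-zero quotient of $\tau$, so it equals $\tau$. As it is a direct summand of $r_{\bar Q}\pi$, we get an embedding $\pi\hookrightarrow i_{\bar Q}\tau$.

The composite $i_Q\tau\to\pi\to i_{\bar Q}\tau$ is a non-zero multiple of $J_0$, so it is injective. Hence $i_Q\tau=\pi$ is irreducible. The same argument applies to $\tau_{t\omega}$, because $\omega(\nu+t\omega)=(1+t)\omega$ defines the same $Q$.

*Step 4: bijectivity.* Injectivity follows from Step 1. An irreducible representation of $G$ with cuspidal support $(M,\sigma_\nu)$ is a constituent of $i_QX$. It is therefore a constituent of $i_Q\tau'$ for some constituent $\tau'$ of $X$, and equals $i_Q\tau'$ by Step 3. ∎

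*Proof of Theorem A.* Let $\pi$ be irreducible and unitary with cuspidal support $(M,\sigma_\nu)$. Suppose that $\omega\ne0$, and write $\pi=i_Q\tau$ as in Proposition 3.

Since $\pi\cong\pi^\dagger$, the pair $(M,\sigma_{-\nu})$ is also a cuspidal support of $\pi$. So some $w\in N_G(M)$ satisfies $w\sigma\cong\sigma$ and $w\nu=-\nu$. By (2), $w\omega=-\omega$. Hence $w$ normalizes $L$ and exchanges $Q$ and $\bar Q$.

The representation $\tau'=w^{-1}(\tau^\dagger)$ of $L$ has cuspidal support $(M,\sigma_\nu)$. By Proposition 3,
$$i_Q\tau'\cong i_{\bar Q}\tau'\cong i_Q(\tau^\dagger)\cong\pi^\dagger\cong i_Q\tau,$$
and therefore $\tau'\cong\tau$. This is assumption 1 of Lemma 2. Assumptions 2 and 3 follow from Proposition 3, since $\pi_t=I_t$. So $\pi$ is not unitary, a contradiction. Hence $\omega=0$, which means $\nu\in\operatorname{span}S(\nu)$. ∎

## 5. Proof of Theorem B

*Part 1.* Theorem A and Lemma 1 give $U_\sigma\subset Z_\sigma$. For the converse, it suffices to show that $\rho=\sum_{\gamma\in\Phi_\sigma^+}\gamma$ lies in $U_\sigma$ for every positive system $\Phi_\sigma^+$.

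Let $L\supseteq M$ be the Levi subgroup for which $\mathfrak a_L^*$ is the orthogonal complement of $\Phi_\sigma$ in $\mathfrak a_M^*$. Then $p_L(\rho)=0$. By (4) and (F4), no $\mu_\alpha$ vanishes at $\sigma_\rho$. Moreover, $\mu_\alpha$ has a pole there exactly when $\mathbb R\alpha$ contains a simple root of $\Phi_\sigma$, and this pole is simple.

The total order is therefore $\operatorname{rank}\Phi_\sigma=\dim\mathfrak a_M^*/\mathfrak a_L^*$. By (F5), $(M,\sigma_\rho)$ supports a discrete series representation of $L$. Inducing it to $G$ gives a unitary representation, so $\rho\in U_\sigma$.

*Part 2.* For a reduced root $\alpha$ of $A_M$, let $P_\alpha\subset M_\alpha$ be the parabolic subgroup with Levi factor $M$ that has $\alpha$ as a root. Put $\rho_\alpha=\rho_{P_\alpha}\in\mathbb R_{>0}\alpha$.

Let $\gamma\in\Phi_\sigma\cap\mathbb R_{>0}\alpha$ and $0\le t<1$. By (F4), $i_{P_\alpha}\sigma_{-t\gamma}$ is irreducible and unitary. Its Jacquet module along $P_\alpha$ has $\sigma_{-t\gamma}$ as a quotient. So (1) gives $(\rho_\alpha-t\gamma,\alpha)\ge0$. Letting $t\to1$ gives $[-\gamma,\gamma]\subset[-\rho_\alpha,\rho_\alpha]$.

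Let $\beta$ run over the positive roots of $A_0$, with multiplicities $m_\beta$. Comparing support functions as in §3 gives
$$Z_0:=\operatorname{conv}(W\rho_0)=\sum_\beta\big[-\tfrac12m_\beta\beta,\ \tfrac12m_\beta\beta\big].$$
Hence
$$Z_\sigma\subset\sum_{\alpha\ \mathrm{mod}\ \pm}[-\rho_\alpha,\rho_\alpha]=p_M(Z_0)\subset Z_0.$$
The last inclusion holds because $p_M$ is the average over $W^M$. ∎

## 6. Proofs of Theorems C and D

Let $\mathfrak j$ be a complex reductive Lie algebra, and let $x\in\mathfrak j$ be such that $\operatorname{ad}x$ is diagonalizable with real eigenvalues. Let $\mathfrak l(x)$ be the subalgebra generated by the eigenspaces with eigenvalue in $[-1,1]$. Let $\mathfrak q(x)$ be the sum of $\mathfrak l(x)$ and the eigenspaces with positive eigenvalue. We allow $\mathfrak{sl}_2$-triples to be zero.

**Lemma 4.**

1. *$\mathfrak q(x)$ is a parabolic subalgebra with Levi factor $\mathfrak l(x)$. All eigenvalues of $x$ on its nilradical $\mathfrak u(x)$ exceed $1$. The element $x$ lies in the FPP of $\mathfrak j$ if and only if $\mathfrak l(x)=\mathfrak j$.*
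2. *If $x\in[\mathfrak l(x),\mathfrak l(x)]$, then $x$ lies in the FPP of $\mathfrak j$.*
3. *Suppose $x=\frac h2+y$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple commuting with $y$. Then $e,h,f\in\mathfrak l(x)$. Let $X\subset\mathfrak j$ be an irreducible $\mathfrak{sl}_2$-submodule of dimension $d$ on which $y$ acts by a real scalar $b$. If $|b|\le\frac{d+1}2$, then $X\subset\mathfrak l(x)$.*

*Proof.* Choose a Cartan subalgebra containing $x$ and any positive system making $x$ dominant. A positive root $\beta$ with $\beta(x)\le1$ is a sum of simple roots with the same property. So $\mathfrak l(x)$ is the standard Levi subalgebra given by these simple roots. Part 1 follows.

In part 2, $x$ has trace zero on the $\mathfrak l(x)$-module $\mathfrak u(x)$. By part 1 this forces $\mathfrak u(x)=0$.

In part 3, the vectors $e,h,f$ have $x$-eigenvalues $1,0,-1$. The eigenvalues of $x$ on $X$ run from $b-\frac{d-1}2$ to $b+\frac{d-1}2$ in steps of $1$. One of them lies in $[-1,1]$, and its eigenvector generates $X$ under $e$ and $f$. ∎

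We identify $\mathfrak a_M^*$ with the space of Galois-fixed hyperbolic elements in the centre of $\mathfrak m^\vee$. For $L\supseteq M$ and $\xi\in\mathfrak a_M^*$, the component of $\xi$ in the centre of $\operatorname{Lie}L^\vee$ is $p_L(\xi)$.

If $\phi$ is tempered, then $\lambda_\phi$ has bounded part $\phi|_{W_k}$ and exponent $h/2$. Here $(e,h,f)$ is the triple defined by $\phi|_{\mathrm{SL}_2}$, and it lies in $\mathfrak j_{\lambda_\phi}$.

*Proof of Theorem C.* Let $\pi$ have cuspidal support $(M,\sigma_\nu)$. Fix compatible embeddings ${}^LM\subset{}^LM_\alpha\subset{}^LG$. By (P2), $\lambda_\sigma=\lambda_0|\cdot|^{h/2}$, where $\lambda_0$ is bounded and fixes a triple $(e,h,f)$ in $\mathfrak m^\vee$.

Let $\mathfrak j$ be the fixed subalgebra of $\lambda_0(W_k)$ in $\mathfrak g^\vee$. It contains the triple and $\mathfrak a_M^*$, and these commute with each other. For $\xi\in\mathfrak a_M^*$, the parameter $\lambda_\sigma|\cdot|^\xi$ has bounded part $\lambda_0$ and exponent $\frac h2+\xi$. By (P1), we may therefore take $\mathfrak j_{\lambda_\pi}=\mathfrak j$, with exponent $x=\frac h2+\nu$.

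Let $\mathfrak l=\mathfrak l(x)$, formed in $\mathfrak j$. We claim that
$$x\in[\mathfrak l,\mathfrak l].\tag{6}$$
By Lemma 4(3), $h=[e,f]\in[\mathfrak l,\mathfrak l]$. By Theorem A, it remains to show that every $\gamma\in S(\nu)$ lies in $[\mathfrak l,\mathfrak l]$.

Let $\gamma\in S(\nu)\cap\mathbb R\alpha$ and put $\mathfrak j_\alpha=\mathfrak j\cap\mathfrak m_\alpha^\vee$. Write $\nu=t\gamma+\nu'$ with $\nu'\in\mathfrak a_{M_\alpha}^*$. Then $|t|\le1$, and $\nu'$ centralizes $\mathfrak j_\alpha$.

By (F4), $(M,\sigma_\gamma)$ supports a discrete series representation of $M_\alpha$. By (P1) and (P2), there is a triple $(e',h',f')$ in $\mathfrak j_\alpha$ with
$$\tfrac{h'}2=\tfrac h2+\gamma.$$
Decompose $\mathfrak j_\alpha$ into irreducible $(e,h,f)$-modules $X$, on each of which $\gamma$ acts by a real scalar $c_X$. The vectors $e'$ and $f'$ lie in the sum of those $X$ on which $\frac h2+\gamma$ has $1$ or $-1$ as an eigenvalue. For such an $X$, of dimension $d$,
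$$|c_X|\le1+\tfrac{d-1}2=\tfrac{d+1}2.$$
Since $\nu$ acts on $X$ by $tc_X$, Lemma 4(3) gives $X\subset\mathfrak l$. Hence $e',f'\in\mathfrak l$, so $h'\in[\mathfrak l,\mathfrak l]$. Then $\gamma=\frac12(h'-h)\in[\mathfrak l,\mathfrak l]$, which proves (6).

By (6) and Lemma 4(2), $x$ lies in $[\mathfrak j,\mathfrak j]$ and in the FPP of $\mathfrak j$. The algebra $\mathfrak l(x)$ formed in $\mathfrak g^\vee$ contains $\mathfrak l$. So Lemma 4(2) also shows that $x$ lies in the FPP of $\mathfrak g^\vee$. ∎

*Proof of Theorem D(1).* Fix $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and normalize using the positive square root of the residue cardinality. The parameters of [GL] and [FS] agree by [LH]. They are compatible with normalized parabolic induction, twisting and central characters [FS, Thm. I.9.6]. This gives (P1).

Let $\pi$ be a discrete series representation of $L$. For $p>3$, Gan, Harris and Sawin [GHS, Thm. 1.2] prove that $\lambda_\pi=\lambda_\phi$ for an $L$-parameter $\phi$ with $\phi(W_k)$ bounded modulo the centre of $L^\vee$. The exponent $z$ of $\phi|_{W_k}$ is then central and Galois-fixed, so $z\in\mathfrak a_L^*$.

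The map ${}^LL\to A_L^\vee$ dual to $A_L\subset L$ kills $\phi(\mathrm{SL}_2)$, and its differential is injective on $\mathfrak a_L^*$. It sends $\lambda_\pi$ to the parameter of the central character of $\pi$ on $A_L$, which is unitary. So $z=0$ and $\phi$ is tempered. This gives (P2), and Theorem C applies. ∎

*Proof of Theorem D(2).* Form $\mathfrak l(\nu)$ in $\mathfrak g^\vee$. Let $\gamma\in S(\nu)\cap\mathbb R\alpha$. After changing the sign of $\gamma$ if necessary, $\nu=t\gamma+\nu'$ with $0\le t\le1$ and $\nu'\in\mathfrak a_{M_\alpha}^*$. Choose a $k$-Borel subgroup of $M_\alpha$ for which $M$ is standard and $\gamma$ is dominant.

Since $\sigma$ is generic, Shahidi's theorem [Sh, Thm. 8.1] says that the positive reducibility point $\gamma$ is $\tilde\alpha$ or $\tilde\alpha/2$. Here $\tilde\alpha\in\mathbb R\alpha$ takes the value $1$ on the simple roots of $\mathfrak m_\alpha^\vee$ outside $\mathfrak m^\vee$, and $0$ on the other simple roots.

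So $\nu$ takes values in $[0,1]$ on all simple roots of $\mathfrak m_\alpha^\vee$, and $\mathfrak m_\alpha^\vee\subset\mathfrak l(\nu)$. Since $p_{M_\alpha}(\gamma)=0$, we have $\gamma\in[\mathfrak m_\alpha^\vee,\mathfrak m_\alpha^\vee]$. Theorem A now gives $\nu\in[\mathfrak l(\nu),\mathfrak l(\nu)]$, so $\mathfrak l(\nu)=\mathfrak g^\vee$ by Lemma 4.

Finally, let $(e,h,f)$ be any triple in $\mathfrak m^\vee$. By Lemma 4(3), $\mathfrak l(\frac h2+\nu)$ contains every eigenspace of $\nu$ with eigenvalue in $[-1,1]$. So it contains $\mathfrak l(\nu)=\mathfrak g^\vee$. ∎

## 7. Proof of Theorem E

In this section $(P=MN,\tau,\nu)$ denotes Langlands data: $P$ is standard, $\tau$ is irreducible and tempered, and $\nu$ is strictly positive on the roots of $P$.

We use the Langlands classification [Re, Ch. VII]. The standard module $i_P\tau_\nu$ has a unique irreducible quotient $\pi^G(\tau,\nu)$. It is the image of $J_{\bar P|P}(\tau_\nu)$, which is regular for these $\nu$. Every irreducible representation arises in this way and determines its data up to conjugacy.

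Let $(e,h,f)$ be the triple of $\phi_\tau$, chosen with $h$ in the standard Cartan subalgebra. The exponent of the infinitesimal character of $\pi^G(\tau,\nu)$ is $x=\frac h2+\nu$. Form $\mathfrak q(x)=\mathfrak l(x)\oplus\mathfrak u(x)$ in $\mathfrak g^\vee$.

**Step 1** (compare [JLLM, Lemma 3.4]). *The algebra $\mathfrak q(x)$ is dual to a standard parabolic subgroup $Q(\tau,\nu)\supseteq P$. This subgroup, and the projection $p_L(\nu)$ for its Levi factor $L$, depend only on the conjugacy class of $x$.*

By Lemma 4(3), $\mathfrak m^\vee\subset\mathfrak l(x)$. So $\mathfrak u(x)$ is a sum of irreducible $(e,h,f)$-modules on which $\nu$ acts by scalars. Each scalar is the average of the eigenvalues of $x$ on that module, so it is positive. Hence $\mathfrak u(x)\subset\mathfrak n^\vee$, and $\mathfrak q(x)\supseteq\mathfrak p^\vee$.

The algebra $\mathfrak q(x)$ is normalized by $M^\vee$ and by $\phi_\tau(W_k)$, since the latter fixes $x$. So it is Galois-stable, and it is dual to a standard $k$-parabolic subgroup containing $P$.

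Suppose that $x'=\operatorname{Ad}(g)x$ comes from data $(P',\tau',\nu')$. Conjugate standard parabolic subalgebras are equal, so $\mathfrak q(x')=\mathfrak q(x)$. Also $\mathfrak l(x')=\mathfrak l(x)$, as both contain the standard Cartan subalgebra. Hence $g\in L^\vee$. So $x$ and $x'$ have the same component in the centre of $\mathfrak l(x)$, that is, $p_L(\nu)=p_L(\nu')$.

**Step 2.** *If $Q=LU$ is standard and contains $Q(\tau,\nu)$, then $\pi^G(\tau,\nu)=i_Q\,\pi^L(\tau,\nu)$.*

Put $\eta=p_L(\nu)$. It is the $W^L$-average of $\nu$, so it is strictly positive on the roots of $Q$ and has stabilizer $W^L$. For a finite length representation $X$ of $L$, let $X^\eta$ be the direct summand whose constituents $Y$ have $\varepsilon(Y)=\eta$. Put
$$F(X)=(r_{\bar Q}i_QX)^\eta,\qquad I^L=i^L_{P\cap L}\tau_\nu.$$

Apply the geometric lemma to $r_{\bar Q}i_P\tau_\nu$. A constituent $Y$ of the piece indexed by $w$ has $\varepsilon(Y)=p_L(w(\nu+\varepsilon'))$, where $\varepsilon'=\varepsilon(Y')$ for a constituent $Y'$ of $r_{M\cap w^{-1}\bar Qw}\tau$. By (F2), $\varepsilon'$ is a non-negative combination of roots on which $w^{-1}\eta$ is negative. Since $\nu$ and $\eta$ are dominant,
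$$(\varepsilon(Y),\eta)\le(\nu,w^{-1}\eta)\le(\nu,\eta)=(\eta,\eta).$$

Suppose $\varepsilon(Y)=\eta$. Then $\eta-w^{-1}\eta$ is a non-negative combination of simple roots and is orthogonal to $\nu$. So it involves only roots of $M$, and is orthogonal to $\eta$. As $\eta$ and $w^{-1}\eta$ have the same length, they are equal, and $w\in W^L$. Thus $F(I^L)\cong I^L$.

The functor $F$ is exact, and every constituent $X$ of $I^L$ occurs in $F(X)$ by the geometric lemma. Comparing lengths shows that $F(\pi^L(\tau,\nu))$ has length one.

Let $\pi'$ be any constituent of $i_Q\pi^L(\tau,\nu)$, with Langlands data $(P',\tau',\nu')$. It is a constituent of $i_P\tau_\nu$. By (S) and Step 1, $P'\subseteq Q$ and $p_L(\nu')=\eta$. So $\pi'$ is a quotient of $i_Q(i^L_{P'\cap L}\tau'_{\nu'})$, and (F1) gives $(r_{\bar Q}\pi')^\eta\neq0$.

Every constituent therefore contributes to $F(\pi^L(\tau,\nu))$, so $i_Q\pi^L(\tau,\nu)$ is irreducible. It is a quotient of $i_P\tau_\nu$, and hence equals $\pi^G(\tau,\nu)$.

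**Step 3.** Suppose that $\pi=\pi^G(\tau,\nu)$ is unitary and that $x$ is not in the FPP. By Lemma 4(1), $Q=Q(\tau,\nu)$ is a proper parabolic subgroup.

Let $\mathcal C\subset\mathfrak a_M^*$ be the cone of $P$-dominant elements. For $\xi\in\mathcal C$, the eigenvalues of $x+\xi$ on $\mathfrak u(x)$ still exceed $1$. So $\mathfrak l(x+\xi)\subseteq\mathfrak l(x)$, and $Q(\tau,\nu+\xi)\subseteq Q$.

Fix an open subgroup $K'\subset K$ and put $d(\xi)=\dim\pi^G(\tau,\nu+\xi)^{K'}$. For $t\ge0$, Step 2 gives $\pi^G(\tau,\nu+\xi+t\rho_Q)=i_Q\big(\pi^L(\tau,\nu+\xi)_{t\rho_Q}\big)$. Therefore
$$d(\xi+t\rho_Q)=d(\xi).\tag{7}$$

The Hermitian dual of $\pi^G(\tau,\nu+\xi)$ is the Langlands quotient of $i_{\bar P}\tau_{-\nu-\xi}$. Since $\pi\cong\pi^\dagger$, some $w\in N_G(M)$ exchanges $P$ and $\bar P$, fixes $\tau$, and sends $\nu$ to $-\nu$. Then $w^2\in M$, so $\iota=-w$ is an involution of $\mathcal C$ fixing $\nu$. Conjugating by $w$ gives $\pi^G(\tau,\nu+\xi)^\dagger\cong\pi^G(\tau,\nu+\iota\xi)$. Therefore
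$$d(\iota\xi)=d(\xi).\tag{8}$$

Put $\omega=\rho_Q+\iota\rho_Q\in\mathcal C$. It is non-zero because $Q\neq G$, and $w\omega=-\omega$. By (7) and (8), for all $t\ge0$,
$$d(t\omega)=d(t\,\iota\rho_Q)=d(t\rho_Q)=d(0).$$
So Lemma 2 applies to $(P,\tau_\nu,\omega)$, with $J_t=J_{\bar P|P}(\tau_{\nu+t\omega})$. It shows that $\pi$ is not unitary, a contradiction. ∎
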